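\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathcal Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Translations and $E$-theory without stabilization]{Translations, the Jiang--Su algebra and $E$-theory without stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$, $B$ be separable $C^*$-algebras; $B$ absorbing the Jiang--Su algebra. We use translations of the suspension coordinate to show that $SB$ and $SB\otimes\K$ are isomorphic in the asymptotic homotopy category. Consequently $E(A,B)=[[SA,SB]]$, and both noncommutative stable homotopy and connective $E$-theory with coefficients in $B$ coincide with $E$-theory. In the other direction we use property (T) to show that this fails for a simple $C^*$-algebra $B$ with a unique trace. We also show that the full $C^*$-algebra of $SL_3(\mathbb Z)$ is not an inductive limit of $C^*$-algebras with finitely generated $K$-theory, which answers a question of Blackadar.
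\end{abstract}

\maketitle

\section{Introduction}

The $E$-theory of Connes and Higson, \cite{CH}, is obtained from the homotopy classes of asymptotic homomorphisms by two operations: suspension, and tensoring with the compact operators $\K$. It is well understood when the first can be omitted, at least for nuclear algebras, \cite{DL,DP}. Omitting the second leads to the noncommutative stable homotopy category, and replacing $\K$ by matrix algebras leads to the connective $E$-theory of Thom, \cite{Thom}. These theories are finer than $E$-theory and much harder to compute. They agree with it on stable algebras, and Mahanta showed that they also do on algebras which absorb the Cuntz algebra $\mathcal O_\infty$, \cite{Ma1}. The reason is that such an algebra contains its own stabilization, cf. \cite{CP}. Mahanta proposed the theory of algebras absorbing the Jiang--Su algebra $\Z$ as the next case to study, \cite{Ma1,Ma2}. This class contains the stably finite algebras of the classification programme, and there the argument breaks down: when $B$ has a faithful trace, every $*$-homomorphism $B\otimes\K\to B$ is zero. As far as we know the groups have not been determined even when $B$ is a UHF algebra. We determine them for all $\Z$-stable $B$. The answer is that the trace makes no difference, and that one suspension is enough to reach $E$-theory.

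Our construction bears some resemblance to the work of Manuilov and Thomsen on translation invariant asymptotic homomorphisms, \cite{MT}. They observed that the translations of $SA$ carry information which the Connes--Higson construction retains, and they recovered an extension from an asymptotic homomorphism by distributing translates of a function along the diagonal of $\K$. We make an exchange in the opposite direction. Copies of a homomorphism which sit in orthogonal corners are replaced by translates which sit in a single corner. Orthogonal copies use up trace and translates do not, so the exchange can be repeated indefinitely inside a finite algebra.

The closest earlier results we know are two unstable ones. Jiang proved that the unitary groups of a $\Z$-stable algebra have the stable homotopy groups, \cite{J}; this concerns homomorphisms defined on $C_0(\mathbb R)$. D\u ad\u arlat and N\'emethi used large multiplicities to put homomorphisms between homogeneous algebras in the stable range, \cite{DN}. Here the domain is an arbitrary separable $C^*$-algebra. In Section \ref{shape} we draw some consequences for the shape theory of Blackadar, \cite{B1}, and answer a question from \cite{B2}. In Section \ref{T} we show that $\Z$-stability cannot be replaced by simplicity.

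Let $S=C_0(0,1)$ and $SA=S\otimes A$. We write $\simeq$ for homotopy, and $[[A,B]]$ for the homotopy classes of asymptotic homomorphisms $(\varphi_t)_{t\in[0,\infty)}:A\to B$. For separable algebras these sets are the morphisms of the \emph{asymptotic homotopy category}, \cite{CH}. The completely positive asymptotic homomorphisms give in the same way a category with morphism sets $[[A,B]]_{cp}$, and $KK(A,B)=[[SA,SB\otimes\K]]_{cp}$ by \cite{HLT}. For any $C^*$-algebra $D$ let
$$
j_n:D\to D\otimes M_n,\qquad j:D\to D\otimes\K
$$
be the maps $d\mapsto d\otimes e_{11}$. The \emph{stable homotopy group} and the \emph{connective $E$-theory group} are
$$
\{A,B\}=\varinjlim_k\,[[S^kA,S^kB]],\qquad bu(A,B)=\varinjlim_{k,n}\,[[S^kA,S^kB\otimes M_n]],
$$
while $E(A,B)=[[S^kA,S^kB\otimes\K]]$ for any $k\geq1$. There are then natural maps
\begin{equation}\label{maps}
[[SA,SB]]\to\{A,B\}\to bu(A,B)\to E(A,B).
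\end{equation}
Our main result is that they are all bijections when $B$ is \emph{$\Z$-stable}, i.e. when $B\cong B\otimes\Z$.

\section{From translations to matrix units}\label{translations}

We extend the functions in $S$ by zero to $\mathbb R$, and let $\tau_s(f)(t)=f(t-s)$. Define $\sigma_n:S\to S$ by
$$
\sigma_n(f)(t)=\sum_{k=0}^{n-1}\tau_k(f)(nt),\quad t\in(0,1).
$$
The summands live on disjoint intervals, so $\sigma_n$ is a $*$-homomorphism. Note that $\sigma_m\circ\sigma_n=\sigma_{mn}$, and that $\sigma_n(z-1)=z^n-1$ when $z(t)=e^{2\pi it}$.

The first lemma is a version of the Eckmann--Hilton argument.

\begin{lem}\label{exchange}
The $*$-homomorphisms $S\to S\otimes M_n$ given by $f\mapsto f\otimes1_n$ and $f\mapsto\sigma_n(f)\otimes e_{11}$ are homotopic.
\end{lem}

\begin{proof}
For $\lambda\in[0,1]$ set
$$
h_\lambda(f)(t)=\sum_{k=0}^{n-1}\tau_{k\lambda}(f)\big((1+(n-1)\lambda)t\big)\,e_{k+1,k+1}.
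$$
Since $\tau_{k\lambda}(f)$ vanishes outside $(0,1+(n-1)\lambda)$, this is a homotopy of $*$-homomorphisms $S\to S\otimes M_n$, and $h_0(f)=f\otimes1_n$. When $\lambda=1$ the $n$ summands live on disjoint intervals. Hence we still have a $*$-homomorphism if each $e_{k+1,k+1}$ is replaced by an arbitrary projection. Move each of them to $e_{11}$ along a path of projections.
\end{proof}

Let
$$
Z_{2,3}=\{g\in C([0,1],M_2\otimes M_3):\ g(0)\in M_2\otimes1,\ g(1)\in1\otimes M_3\}
$$
be the dimension drop algebra.

\begin{lem}\label{rho}
There is a $*$-homomorphism $\rho:S\otimes M_2\to S\otimes Z_{2,3}$ such that $\rho\circ j_2$ is homotopic to $f\mapsto f\otimes1$.
\end{lem}

\begin{proof}
Let $\iota:M_2\to M_3$ be the inclusion of the upper left corner. Define $\rho_0,\rho_1:S\otimes M_2\to S\otimes M_2\otimes M_3$ by
$$
\rho_0(f\otimes x)=\sigma_2(f)\otimes x\otimes1_3,\qquad \rho_1(f\otimes x)=\sigma_3(f)\otimes1_2\otimes\iota(x).
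$$
By Lemma \ref{exchange} they are homotopic to
$$
f\otimes x\mapsto\sigma_6(f)\otimes x\otimes e_{11}\quad\text{and}\quad f\otimes x\mapsto\sigma_6(f)\otimes e_{11}\otimes\iota(x),
$$
respectively. The embeddings $x\mapsto x\otimes e_{11}$ and $x\mapsto e_{11}\otimes\iota(x)$ of $M_2$ in $M_6$ both have multiplicity one. They are therefore unitarily equivalent, and hence homotopic. So there is a homotopy from $\rho_0$ to $\rho_1$. Since $\rho_0$ takes values in $S\otimes M_2\otimes1$ and $\rho_1$ in $S\otimes1\otimes M_3$, this homotopy is a $*$-homomorphism $\rho:S\otimes M_2\to S\otimes Z_{2,3}$.

When $D$ is unital, the formula $u=1+\theta(z-1)$ identifies the $*$-homomorphisms $\theta:S\to SD$ with the loops $u$ in the unitary group $U(D)$ which are based at $1$. Homotopies correspond to homotopies. It remains therefore to compare two elements of $\pi_1(U(Z_{2,3}))$. Evaluation at the end points is a fibration
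$$
U(Z_{2,3})\to U(2)\times U(3),
$$
because it is a pull back of the fibration $C([0,1],U(6))\to U(6)\times U(6)$. Its fibre is the loop space $\Omega U(6)$, and $\pi_1(\Omega U(6))=\pi_2(U(6))=0$. It follows that the fibration is injective on $\pi_1$.

The loop of $\rho\circ j_2$ is mapped to $\big(\diag(z^2,1),\diag(z^3,1,1)\big)$, and the loop of $f\mapsto f\otimes1$ is mapped to $(z1_2,z1_3)$. In both cases the determinants are $(z^2,z^3)$. Since the determinant induces an isomorphism on the fundamental group of $U(n)$, the two loops are homotopic.
\end{proof}

We shall use the following properties of $\Z$:
\begin{enumerate}
\item[a)] $\Z\otimes\Z\cong\Z$, \cite{JS},
\item[b)] there is a unital $*$-homomorphism $Z_{2,3}\to\Z$, \cite{JS,R}, and
\item[c)] every unital endomorphism of $\Z$ is homotopic to the identity.
\end{enumerate}
The last one holds because, by Theorem 2.2 of \cite{DW}, such an endomorphism is the pointwise limit of $\operatorname{Ad}u_t$ for a continuous path of unitaries $u_t$ with $u_0=1$.

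\begin{lem}\label{r}
Let $B$ be $\Z$-stable and set $D=SB$. There is a $*$-homomorphism $r:D\otimes M_2\to D$ such that $r\circ j_2\simeq\id_D$.
\end{lem}

\begin{proof}
By a) and b) there is a unital $*$-homomorphism $\mu:\Z\otimes Z_{2,3}\to\Z$, and by c) the map $y\mapsto\mu(y\otimes1)$ is homotopic to $\id_\Z$. Since $B\cong B\otimes\Z$, we get a $*$-homomorphism $\nu:B\otimes Z_{2,3}\to B$ such that $b\mapsto\nu(b\otimes1)$ is homotopic to $\id_B$. Let $r$ be the composition
$$
S\otimes B\otimes M_2\xrightarrow{\ \rho\otimes\id_B\ }S\otimes B\otimes Z_{2,3}\xrightarrow{\ \id_S\otimes\nu\ }S\otimes B,
$$
where $\rho$ acts on the first and the last factor. By Lemma \ref{rho}, $r\circ j_2$ is homotopic to $f\otimes b\mapsto f\otimes\nu(b\otimes1)$, and hence to the identity.
\end{proof}

\section{From matrix units to the compact operators}\label{compacts}

In this section $B$ is separable and $\Z$-stable, and $D=SB$. We iterate Lemma \ref{r} to obtain an inverse of $j:D\to D\otimes\K$.

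Consider $M_{2^k}$ as the corner $e_{11}\otimes M_{2^k}$ of $M_{2^{k+1}}=M_2\otimes M_{2^k}$, so that $\bigcup_kM_{2^k}$ is dense in $\K$. Let $P_k$ be the unit of $M_{2^k}$. Define $*$-homomorphisms $r_k:D\otimes M_{2^k}\to D$ by
$$
r_0=\id_D,\qquad r_{k+1}=r_k\circ(r\otimes\id_{M_{2^k}}).
$$
The restriction of $r_{k+1}$ to $D\otimes M_{2^k}$ is $r_k\circ((r\circ j_2)\otimes\id)$. By Lemma \ref{r} we can choose a homotopy $(R^k_s)_{s\in[0,1]}$ from $r_k$ to this restriction. For $x\in D\otimes\K$, $k\geq0$ and $s\in[0,1]$, set
\begin{equation}\label{psi}
\begin{split}
\psi_{2k+s}(x)&=R^k_s(P_kxP_k),\\
\psi_{2k+1+s}(x)&=r_{k+1}\big((1-s)P_kxP_k+sP_{k+1}xP_{k+1}\big).
\end{split}
\end{equation}
The formulas agree when they overlap.

\begin{lem}\label{left}
$\psi=(\psi_t)_{t\in[0,\infty)}:D\otimes\K\to D$ is a completely positive asymptotic homomorphism. Furthermore,
\begin{enumerate}
\item[1)] $\psi_t\circ j$ is a $*$-homomorphism for all $t$, and $\psi_0\circ j=\id_D$,
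\item[2)] $\psi\circ j\simeq\id_D$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $\psi_t$ is a completely positive contraction, and $t\mapsto\psi_t(x)$ is continuous. When $t\geq2k$, the restriction of $\psi_t$ to $D\otimes M_{2^k}$ is a $*$-homomorphism. These subalgebras have dense union, so $\psi$ is an asymptotic homomorphism. The case $k=0$ gives 1). The homotopy in 2) is the family of $*$-homomorphisms $\Psi_t:D\to C([0,1],D)$ given by $\Psi_t(d)(\lambda)=\psi_{\lambda t}(j(d))$.
\end{proof}

\begin{lem}\label{right}
$j\circ\psi\simeq\id_{D\otimes\K}$, through completely positive asymptotic homomorphisms. For each $n$, the map $j_n:D\to D\otimes M_n$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Let $j':D\otimes\K\to D\otimes\K\otimes\K$ be the map $d\otimes x\mapsto d\otimes x\otimes e_{11}$. Then
$$
j\circ\psi_t=(\psi_t\otimes\id_\K)\circ j'.
$$
The flip of $\K\otimes\K$ is implemented by a unitary, and the unitary group of a Hilbert space is connected. Hence
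\begin{equation}\label{flip}
j'\simeq j\otimes\id_\K .
\end{equation}
Using Lemma \ref{left} we find that
$$
j\circ\psi\simeq(\psi\circ j)\otimes\id_\K\simeq\id_{D\otimes\K}.
$$

For the second assertion choose $k$ with $2^k\geq n$, and let $q$ be the restriction of $r_k$ to $D\otimes M_n$. Then $q\circ j_n\simeq\id_D$. The same calculation, with $M_n$ in place of $\K$, shows that $j_n\circ q\simeq(q\circ j_n)\otimes\id_{M_n}\simeq\id$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $A$ and $B$ be separable $C^*$-algebras, $B$ $\Z$-stable. Then $j:SB\to SB\otimes\K$ is an isomorphism in the asymptotic homotopy category, and the maps
$$
[[SA,SB]]\to\{A,B\}\to bu(A,B)\to E(A,B)
$$
are bijections. Similarly, $[[SA,SB]]_{cp}\to KK(A,B)$ is a bijection.
\end{thm}

\begin{proof}
By Lemmas \ref{left} and \ref{right}, $\psi$ is an inverse of $j$, also in the completely positive category. This gives the first and the last statement. For $k,n\geq1$ the algebra $S^{k-1}B\otimes M_n$ is $\Z$-stable, so the map
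$$
[[S^kA,S^kB\otimes M_n]]\to[[S^kA,S^kB\otimes\K]]=E(A,B)
$$
is a bijection. These maps are compatible with the inductive systems which define $\{A,B\}$ and $bu(A,B)$. Hence all the maps in (\ref{maps}) are bijections.
\end{proof}

The same construction applies to any homology theory. By this we mean a sequence $F_n$, $n\in\mathbb Z$, of homotopy invariant functors from separable $C^*$-algebras to abelian groups, together with natural long exact sequences for the semisplit extensions. No stability or continuity is assumed.

\begin{cor}\label{homology}
Let $F_*$ be a homology theory and let $B$ be separable and $\Z$-stable. Then $j_*:F_n(B)\to F_n(B\otimes\K)$ is an isomorphism and $F_{n+2}(B)\cong F_n(B)$, for all $n$.
\end{cor}

\begin{proof}
The cone extension gives a natural isomorphism $F_{n+1}(B)\cong F_n(SB)$, so for the first assertion we may replace $B$ by $D=SB$. Set
$$
\mathcal E=\Big\{(x,g)\in(D\otimes\K)\oplus C_b([0,\infty),D):\ \lim_{t\to\infty}\|g(t)-\psi_t(x)\|=0\Big\}.
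$$
The projection $\kappa:\mathcal E\to D\otimes\K$ has the completely positive section $x\mapsto(x,(\psi_t(x))_t)$, and its kernel $C_0([0,\infty),D)$ is contractible. Hence $\kappa_*$ is invertible. For the same reason $(\kappa\otimes\id_\K)_*$ is invertible. With $\ev_0(x,g)=g(0)$, set
$$
\alpha=(\ev_0)_*\circ\kappa_*^{-1},\qquad \alpha'=(\ev_0\otimes\id_\K)_*\circ(\kappa\otimes\id_\K)_*^{-1}.
$$
By 1) of Lemma \ref{left}, $j$ lifts to a $*$-homomorphism $D\to\mathcal E$ whose composition with $\ev_0$ is the identity. Therefore $\alpha\circ j_*=\id$ and $\alpha'\circ(j\otimes\id_\K)_*=\id$. Naturality of the corner embedding and (\ref{flip}) give
$$
j_*\circ\alpha=\alpha'\circ j'_*=\alpha'\circ(j\otimes\id_\K)_*=\id .
$$
This proves the first assertion.

It follows that $F_n(\,\cdot\otimes\Z)$ is homotopy invariant, stable and split exact. Such a functor factors through $KK$, \cite{H}. Hence $F_{n+2}(B)\cong F_n(S^2B)\cong F_n(B)$.
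\end{proof}

\begin{rmk}\label{sharp}
\emph{Both the suspension and the asymptotic parameter are needed in Theorem \ref{main}. The set $[[\mathbb C,\Z]]$ has two elements, whereas $[[\mathbb C,\Z\otimes\K]]$ is infinite. And when $B$ has a faithful tracial state, $SB$ has a faithful bounded trace. Since a stable algebra has no non-zero bounded trace, every $*$-homomorphism $SB\otimes\K\to SB$ is then zero. In particular, $S\Z$ and $S\Z\otimes\K$ are not homotopy equivalent.}
\end{rmk}

\section{Relation to shape theory}\label{shape}

D\u ad\u arlat proved that two separable $C^*$-algebras are shape equivalent if and only if they are isomorphic in the asymptotic homotopy category, \cite{D}. In particular, $A$ and $B$ are $E$-equivalent if and only if $SA\otimes\K$ and $SB\otimes\K$ are shape equivalent. Theorem \ref{main} removes the stabilization.

\begin{cor}\label{shapecor}
Let $A$ and $B$ be separable and $\Z$-stable. Then $SB$ is shape equivalent to $SB\otimes\K$. Consequently $SA$ and $SB$ are shape equivalent if and only if $A$ and $B$ are $E$-equivalent.
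\end{cor}

For example, $S\Z$, $S\mathcal O_\infty$ and $S\K$ have the same shape. For $d\geq1$, the shape of $C_0(\mathbb R^d)\otimes\Z$ depends only on the parity of $d$.

Blackadar asked whether every separable $C^*$-algebra is an inductive limit of semiprojective ones, \cite{B1}. Thiel showed that the class of such limits is closed under shape equivalence, and that it contains $SB\otimes\K$ whenever $B$ is separable and nuclear, satisfies the UCT and has torsion-free $K$-theory, \cite{Thiel}. Combined with Corollary \ref{shapecor} this gives the following.

\begin{cor}\label{limits}
Let $B$ be a separable, nuclear, $\Z$-stable $C^*$-algebra which satisfies the UCT and has torsion-free $K$-theory. Then $SB$ is an inductive limit of semiprojective $C^*$-algebras.
\end{cor}

Corollary \ref{limits} is obtained from models with finitely generated $K$-theory. Blackadar observed in Section 2 of \cite{B2} that a semiprojective $C^*$-algebra has finitely generated $K$-theory provided it is an inductive limit of $C^*$-algebras which do, and he left open whether every separable $C^*$-algebra is such a limit. We show that this is not so. The proof is independent of the preceding sections. It uses the representations $\pi_n\otimes\overline{\pi}_m$ of a Kazhdan group, in the manner of Wassermann, \cite{W}.

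Recall that when $G$ has property (T) there is a projection $p_G\in C^*(G)$, the Kazhdan projection, whose image in any unitary representation of $G$ is the projection onto the invariant vectors, \cite{AW}.

\begin{thm}\label{fg}
Let $G$ be an infinite residually finite group with property (T), e.g. $SL_3(\mathbb Z)$. If $C^*(G)=\varinjlim A_i$, then $K_0(A_i)$ has infinite rank for all large $i$.
\end{thm}

\begin{proof}
Choose pairwise inequivalent irreducible representations $\pi_m:G\to U(k_m)$, $m\in\mathbb N$. This is possible because $G$ is infinite and residually finite. Set $N=\prod_mM_{k_m}$, and let $p\in C^*(G)\otimes_{\max}N$ be the image of $p_G$ under the representation
$$
g\mapsto g\otimes\big(\overline{\pi}_m(g)\big)_m .
$$
Both $K_0$ and the maximal tensor product commute with inductive limits. For all large $i$, the class $[p]$ is therefore the image of an element $x\in K_0(A_i\otimes_{\max}N)$.

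The projection $N\to M_{k_m}$ maps $x$ to an element $x_m\in K_0(A_i\otimes M_{k_m})=K_0(A_i)$. Let $\chi_n:K_0(A_i)\to\mathbb Z$ be induced by $A_i\to C^*(G)\xrightarrow{\pi_n}M_{k_n}$. Then $\chi_n(x_m)$ is the dimension of the space of invariant vectors of $\pi_n\otimes\overline{\pi}_m$. By Schur's lemma, $\chi_n(x_m)=\delta_{nm}$. Hence the $x_m$ are linearly independent.
\end{proof}

Thus either $C^*(SL_3(\mathbb Z))$ is not an inductive limit of semiprojective $C^*$-algebras, or there is a semiprojective $C^*$-algebra whose $K_0$-group has infinite rank.

\section{Stabilization and property (T)}\label{T}

In this section we show that Theorem \ref{main} fails for a simple $C^*$-algebra, however many suspensions are allowed. The argument combines Skandalis' use of the Kazhdan projection, \cite{Sk}, with the rigidity argument of Connes, \cite{C}.

Let $G$ be a torsion-free cocompact lattice in $Sp(2,1)$. Let $M$ be its group von Neumann algebra, with trace $\operatorname{tr}$, and set $B=C^*_r(G)\subseteq M$. Let $C$ be the $C^*$-algebra on $L^2(M)$ generated by the unitaries $\lambda'_g\xi=\xi\lambda_g^*$. Let
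$$
\pi:B\otimes_{\max}C\to\mathbb B(L^2(M))
$$
be the product representation. For any $C^*$-algebra $X$, set
$$
J(X)=\ker\big(X\otimes_{\max}C\to X\otimes_{\min}C\big).
$$
We use the following facts, for which see \cite{Sk} and \cite{BO}:
\begin{enumerate}
\item[i)] $G$ is infinite, has property (T), and its non-trivial conjugacy classes are infinite,
\item[ii)] $C$ is exact, and
\item[iii)] $\pi(J(B))$ consists of compact operators.
\end{enumerate}
The last one is the Akemann--Ostrand property. The algebra $B$ is simple and has a unique tracial state, \cite{dlH}.

Let $p\in B\otimes_{\max}C$ be the image of $p_G$ under $g\mapsto\lambda_g\otimes\lambda'_g$. In the minimal tensor product this representation is a multiple of the regular one, so $p\in J(B)$. By i), $\pi(p)$ is the rank one projection onto $\mathbb C1$.

Set $\fA Y=C_b([0,\infty),Y)/C_0([0,\infty),Y)$. An asymptotic homomorphism $\varphi:X\to Y$ defines a $*$-homomorphism $X\to\fA Y$.

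\begin{lem}\label{functor}
The formula $x\otimes c\mapsto\varphi_t(x)\otimes c$ defines a $*$-homomorphism $X\otimes_{\max}C\to\fA(Y\otimes_{\max}C)$, which restricts to an asymptotic homomorphism $J(\varphi):J(X)\to J(Y)$. The homotopy class of $J(\varphi)$ depends only on that of $\varphi$.
\end{lem}

\begin{proof}
The first statement follows from the universal property of $\otimes_{\max}$. By ii), $\fA Y\otimes_{\min}C$ is the quotient of $C_b([0,\infty),Y)\otimes_{\min}C$ by $C_0([0,\infty),Y)\otimes_{\min}C$. Hence the same formula defines a $*$-homomorphism
$$
X\otimes_{\min}C\to\fA(Y\otimes_{\min}C),
$$
cf. \cite{GHT}. It follows that $J(X)$ is mapped into the kernel of $\fA(Y\otimes_{\max}C)\to\fA(Y\otimes_{\min}C)$, which is $\fA J(Y)$. Finally, $J(L\otimes Y)=L\otimes J(Y)$ when $L$ is nuclear. With $L=C[0,1]$ this gives the homotopy invariance.
\end{proof}

Fix a free ultrafilter $\omega$ on $\mathbb N$. Let $\mathcal H$ be the ultrapower of the Hilbert space $L^2(M)$, and let $M_\omega$ be the norm ultrapower of $M$. It acts on $\mathcal H$ from the left and from the right.

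\begin{lem}\label{rigid}
Let $\mathcal H_0\subseteq\mathcal H$ be a closed subspace which is invariant under the right action of $M_\omega$. Let $u$ be a unitary representation of $G$ on $\mathcal H_0$ which commutes with this action. If $\xi\in\mathcal H_0$ is a unit vector such that $u_g\xi=\xi\lambda_g$ for all $g$, then $\xi$ is represented by a sequence of unitaries in $M$.
\end{lem}

\begin{proof}
Represent $\xi$ by unit vectors $\xi_n\in L^2(M)$. For $x=(x_n)\in M_\omega$ we have
$$
\langle\xi\lambda_gx\lambda_g^*,\xi\rangle=\langle u_g\xi x,u_g\xi\rangle=\langle\xi x,\xi\rangle=\lim_\omega\operatorname{tr}(|\xi_n|^2x_n).
$$
Since $x$ is arbitrary, this means that
$$
\lim_\omega\big\|\lambda_g^*|\xi_n|^2\lambda_g-|\xi_n|^2\big\|_1=0 .
$$
By the Powers--St\o rmer inequality, $\lim_\omega\|\lambda_g^*|\xi_n|\lambda_g-|\xi_n|\|_2=0$ for all $g$. It follows from i) that the conjugation representation of $G$ on $L^2(M)\ominus\mathbb C1$ has no almost invariant vectors. As $|\xi_n|$ is a positive unit vector, we conclude that $\lim_\omega\||\xi_n|-1\|_2=0$. Since $M$ is finite, we can write $\xi_n=v_n|\xi_n|$ with $v_n\in M$ unitary. Then $(v_n)$ represents $\xi$.
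\end{proof}

\begin{thm}\label{counter}
Let $B=C^*_r(G)$ be as above. The map
$$
\{B\otimes M_2,B\}\to E(B\otimes M_2,B)
$$
is not surjective. More precisely, the inverse of the $E$-equivalence $j_2:B\to B\otimes M_2$ is not in its image.
\end{thm}

\begin{proof}
Assume to reach a contradiction that for some $k\geq1$ there is an asymptotic homomorphism $\varphi:S^kB\otimes M_2\to S^kB$ such that $j\circ\varphi\circ j_2\simeq j$. By iii) and Lemma \ref{functor},
$$
\theta_t(f)=(\id\otimes\pi)\big(J(\varphi)_t(f\otimes p\otimes e_{11})\big)
$$
is an asymptotic homomorphism $S^k\to S^k\otimes\K(L^2(M))$, and $j\circ\theta$ is homotopic to $f\mapsto f\otimes\pi(p)\otimes e_{11}$. The latter map is non-zero on $K$-theory, so $\theta$ is not asymptotically zero. Hence there are $f\in S^k$, $\delta>0$, a sequence $t_n\to\infty$ and points $y_n\in(0,1)^k$ such that
$$
\|\theta_{t_n}(f)(y_n)\|\geq\delta\quad\text{for all }n.
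$$

Let $\Phi(x)$ be left multiplication by $(\varphi_{t_n}(x)(y_n))_n\in M_\omega$. Then $\Phi$ is a representation of $S^kB\otimes M_2$ on $\mathcal H$ which commutes with the right action of $M_\omega$, and in particular with $C$. Let $\Pi$ be the product representation of $(S^kB\otimes M_2)\otimes_{\max}C$. On elementary tensors, and hence everywhere, $\Pi$ is the ultraproduct of the maps obtained from Lemma \ref{functor} by evaluating at $t_n$ and $y_n$ and applying $\pi$. Therefore
\begin{equation}\label{nonzero}
\|\Pi(f\otimes p\otimes e_{11})\|\geq\delta .
\end{equation}

Let $\mathcal H_0$ be the essential subspace of $\Phi$. Extending $\Phi$ to the multiplier algebra, we obtain on $\mathcal H_0$ a unitary representation $u$ of $G$ and matrix units $E_{ab}$, $a,b\in\{1,2\}$. They commute with each other and with the right action of $M_\omega$. Let $P$ be the projection onto the vectors in $\mathcal H_0$ which are fixed by all $u_g\lambda'_g$. Then
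$$
\Pi(f\otimes p\otimes e_{11})=\Phi(f\otimes1\otimes1)E_{11}P .
$$
By (\ref{nonzero}) there is a unit vector $\xi_1$ in the range of $E_{11}P$. Set $\xi_2=E_{21}\xi_1$, which is also a unit vector in the range of $P$.

By Lemma \ref{rigid} both vectors are represented by sequences of unitaries. Hence $\xi_2=\xi_1w$ for a unitary $w\in M_\omega$. But then
$$
0=E_{11}\xi_2=(E_{11}\xi_1)w=\xi_2,
$$
which is absurd.
\end{proof}

We close with two questions which are not answered here. Theorems \ref{main} and \ref{counter} do not characterize the algebras $B$ for which the maps (\ref{maps}) are bijections; the proof of the former uses only a $*$-homomorphism $B\otimes Z_{2,3}\to B$ whose restriction to $B\otimes1$ is homotopic to the identity. And we cannot tell which of the two alternatives after Theorem \ref{fg} holds, so Blackadar's question on inductive limits of semiprojective $C^*$-algebras is left open in general.

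\end{document}
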